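\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypotheses}[theorem]{Hypotheses}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathcal G}
\newcommand{\nm}[1]{\|#1\|}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{\bfseries\large GENERIC LOSS OF SMOOTHNESS FOR THREE-DIMENSIONAL STRATIFIED FLOWS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Yudovich conjectured that ideal incompressible flows typically lose smoothness as time goes to infinity. We prove a quantitative form of this conjecture for the three-dimensional inviscid Boussinesq equations, with or without rotation, in a periodic layer with a flat wall. No symmetry, sign or smallness is assumed. Let $\omega$ be the absolute vorticity, $\rho$ the density and $q=\omega\cdot\nabla\rho$ the potential vorticity. For an explicit open and dense set of smooth data,
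\[
\nm{\omega\cdot\nabla q(t)}_{L^1}\ge ct-C
\]
throughout the lifespan of the solution. Every $H^s$ norm of the solution with $s\ge2$ therefore grows algebraically. The gradients of the transported scalars $(\rho,q)$ and the $C^3$ norm of the velocity each reach size $t^{1/3}$ by time $t$. In particular, every steady state has arbitrarily small smooth perturbations that blow up in finite or infinite time. The $L^1$ estimate also holds for the variable-density Euler equations with gravity when the velocity and the density contrast are small.

The proofs rest on a second application of Ertel's theorem. A suitable material average of $\omega\cdot\nabla q$ changes at a rate equal to the potential energy of a nonnegative transported weight, and incompressibility keeps this energy away from zero.
\end{abstract}

\tableofcontents

\section{Introduction}

A rotating, stratified, ideal fluid is described in the Boussinesq approximation by
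\begin{equation}\label{eq:B}
\begin{cases}
\partial_tu+u\cdot\nabla u+fe_3\times u+\nabla p=-\rho e_3,\\
\partial_t\rho+u\cdot\nabla\rho=0,\\
\dv u=0,\qquad u\cdot n|_{\partial\Omega}=0.
\end{cases}
\end{equation}
Here $u$ is the velocity, $\rho$ is the density anomaly, and $f\in\R$ is the Coriolis parameter, which may vanish. By Ertel's theorem \cite{E42}, the potential vorticity
\begin{equation}\label{eq:q}
q:=\omega\cdot\nabla\rho,\qquad \omega:=\curl u+fe_3,
\end{equation}
is constant along particle paths. It plays the role that the scalar vorticity plays for planar Euler flow. In both cases the conservation law controls the size of the scalar and says nothing about its gradient.

Yudovich \cite{Y74} conjectured that a substantial set of ideal flows has unbounded vorticity gradients, and that this set is dense enough to destabilize every steady flow; see \cite{MSY08} for this formulation. The purpose of this article is to answer the corresponding question for \eqref{eq:B} in three dimensions.

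\subsection{Previous literature on the Euler equations}

In two dimensions, Nadirashvili \cite{N91} used the relative motion of two walls to construct wandering solutions, and Kiselev and \v{S}ver\'ak \cite{KS14} obtained double exponential growth for symmetric data in a disk. Instability in smooth norms was studied in \cite{MSY08}. Drivas, Elgindi and Jeong \cite{DEJ24} proved generic growth near a large class of stable steady states. Recently, Alazard and Said \cite{AS26} confirmed the conjecture for smooth planar flows in the sense of Baire category.

In three dimensions, finite-time singularities from smooth data have been constructed; see \cite{CH22,Z26,ABC26} and the references there. These works concern specially designed data. The survey \cite{DE23} covers earlier results on finite-time and infinite-time growth, including growth for axisymmetric flows between two cylinders.

\subsection{Previous literature on stratified fluids}

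Unbounded growth of vorticity and circulation in stratified fluids was studied by Yudovich \cite{Y00}. The work closest to ours is that of Kiselev, Park and Yao \cite{KPY25} on the two-dimensional Boussinesq equations. In a strip, they find a vorticity integral that grows linearly and combine it with the energy bound to obtain faster growth of stronger norms. They impose a mirror symmetry, and a sign condition on the density along two segments joining the walls. They also observe that the linear bound survives without the symmetry. Our first theorem is likewise based on a monotone integral.

For the three-dimensional system, the field $\nabla\rho\times\nabla q$ has been proposed as a diagnostic of small-scale creation by Kurgansky and Tatarskaya \cite{KT87} and by Gibbon and Holm \cite{GH10}. We are not aware of an earlier proof of unbounded growth for a dense set of three-dimensional solutions of \eqref{eq:B}.

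\subsection{A second application of Ertel's theorem}

In three dimensions, a horizontal density gradient does not force any growth. For instance, let $f\neq0$, let $\Omega$ be a flat layer, and let $P(x_1,x_3)$ be smooth and periodic in $x_1$. Then
\begin{equation}\label{eq:wind}
u=(0,\partial_1P/f,0),\qquad \rho=-\partial_3P,\qquad p=P
\end{equation}
is a steady solution. The tilting of vortex lines exactly cancels the torque due to buoyancy.

We therefore use a quantity on which tilting and stretching have no effect. Define
\begin{equation}\label{eq:KB}
K:=\omega\cdot\nabla q,\qquad B:=\nabla\rho\times\nabla q.
\end{equation}
Ertel's computation, applied to $q$ in place of $\rho$, gives
\[
(\partial_t+u\cdot\nabla)K=B_3=\partial_1\rho\,\partial_2q-\partial_2\rho\,\partial_1q .
\]
In the interior, the right-hand side may change sign along a trajectory. On a horizontal wall it is the Jacobian of two scalars transported within the wall, so it cannot change sign.

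\subsection{Main results and organization}

We work in the layer
\[
\Omega=\{x=(x_h,x_3)\ |\ x_h\in\T^2,\ 0<x_3<H(x_h)\},\qquad \Sigma:=\T^2\times\{0\},
\]
where $\T=\R/2\pi\mathbb Z$ and $H$ is any smooth positive function. After a reflection in $x_3$, this also covers an ocean with a flat rigid lid and arbitrary bottom topography. Let $\mathcal X$ be the space of pairs $(u_0,\rho_0)\in C^\infty(\overline\Omega)$ with $\dv u_0=0$ and $u_0\cdot n|_{\partial\Omega}=0$. A subscript $0$ indicates an initial value.

\begin{definition}
The set $\G\subseteq\mathcal X$ consists of the data for which $\omega_{0,3}B_{0,3}$ is nonzero at some point of $\Sigma$.
\end{definition}

Section \ref{sec:setting} collects the transport identities and shows that $\G$ is open and dense. In Section \ref{sec:bulk} we prove the first main result.

\begin{theorem}\label{thm:bulk}
The set $\G$ is open in the $C^2$ topology and dense in the $C^\infty$ topology of $\mathcal X$. Let $(u,\rho)$ be a smooth solution of \eqref{eq:B} on $[0,T)$, $T\le\infty$, with data in $\G$. Then there are $c,C>0$ such that
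\begin{equation}\label{eq:L1}
\nm{\omega\cdot\nabla q(t)}_{L^1}\ge ct-C\qquad\text{for all }0\le t<T.
\end{equation}
Moreover, for each integer $s\ge2$ there is $c_s>0$ such that
\begin{equation}\label{eq:Hs}
1+\nm{u(t)}_{H^s}+\nm{\rho(t)}_{H^s}\ge c_s\,t^{\frac{2s(s-1)}{4s+3}}\qquad\text{for all }0\le t<T.
\end{equation}
\end{theorem}

The quantity $K$ involves both the velocity and the density, so Theorem \ref{thm:bulk} does not say which of them degenerates. In Section \ref{sec:wall} we show that the transported scalars and the velocity both do.

\begin{theorem}\label{thm:wall}
Under the assumptions of Theorem \ref{thm:bulk}, there is $c>0$ such that, for all $1\le t<T$,
\begin{align}
1+\sup_{0\le\tau\le t}\big(\nm{\nabla_h\rho(\tau)}_{L^\infty(\Sigma)}+\nm{\nabla q(\tau)}_{L^\infty(\Sigma)}\big)&\ge c\,t^{1/3},\label{eq:scalars}\\
1+\sup_{t-1\le\tau\le t}\nm{u(\tau)}_{C^3(\overline\Omega)}&\ge c\,t^{1/3}.\label{eq:velocity}
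\end{align}
\end{theorem}

Local existence of smooth solutions follows from the classical energy method, as in \cite{T75}. The two theorems then give the following form of Yudovich's conjecture.

\begin{corollary}
For an open and dense set of data in $\mathcal X$, either the smooth solution of \eqref{eq:B} has a finite lifespan, or $(\rho,q)$ is unbounded in $C^1$ and $u$ is unbounded in $C^3$. In particular, this alternative holds for arbitrarily small smooth perturbations of any smooth steady state.
\end{corollary}

The mechanism does not depend on the Boussinesq approximation. For $g>0$, consider the variable-density Euler equations
\begin{equation}\label{eq:IE}
\rho(\partial_tu+u\cdot\nabla u)+\nabla p=-g\rho e_3,\qquad
\partial_t\rho+u\cdot\nabla\rho=0,\qquad \dv u=0,\qquad u\cdot n|_{\partial\Omega}=0,
\end{equation}
whose local theory can be found in \cite{BV80}.

\begin{theorem}\label{thm:IE}
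Let $(v,\sigma)$ belong to the set $\G$ defined with $f=0$. There is $\varepsilon_*>0$ such that, if $0<\varepsilon,\varepsilon'\le\varepsilon_*$, every smooth solution of \eqref{eq:IE} on $[0,T)$ with $u_0=\varepsilon'v$ and $\rho_0=1+\varepsilon\sigma$ satisfies
\[
\nm{\curl(\rho u)\cdot\nabla(\curl u\cdot\nabla\rho)}_{L^1}\ge ct-C,
\qquad 1+\nm u_{H^2}+\nm\rho_{H^2}\ge c\,t^{1/4}
\]
for all $0\le t<T$, with $c,C>0$ depending on the data.
\end{theorem}

\begin{remark}
All constants are independent of $T$. We do not decide which solutions are global. The results say nothing about the homogeneous Euler equations, since data with constant density lie outside $\G$. Further limitations are discussed in Section \ref{sec:discussion}.
\end{remark}

\section{Setting and preliminaries}\label{sec:setting}

This section fixes notation and records the identities on which the proofs rest.

\subsection{Hypotheses and notation}

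We write $D_t=\partial_t+u\cdot\nabla$, $\nabla_h=(\partial_1,\partial_2)$ and $V_h=(V_1,V_2)$. The norm of $L^p(\Omega)$ is $\nm\cdot_p$, and $|E|$ is the area of a set $E\subseteq\Sigma$. A scalar $\theta$ is \emph{transported} if $D_t\theta=0$. The flow map $X_t$ is a volume-preserving diffeomorphism of $\overline\Omega$ that maps each boundary component onto itself. Except in Section \ref{sec:IE}, we assume the following.

\begin{hypotheses}\label{hyp}
The pair $(u,\rho)\in C^\infty(\overline\Omega\times[0,T))$ solves \eqref{eq:B}, and $a_*\in\Sigma$ is a point where $\omega_{0,3}B_{0,3}\neq0$. The constants $c,C>0$, and those implicit in $\lesssim$, depend only on $\Omega$, $f$, the data and, where relevant, the Sobolev index.
\end{hypotheses}

The energy $\frac12\nm u_2^2+\int_\Omega x_3\rho\,dx$ is conserved and $\rho$ is transported. Hence
\begin{equation}\label{eq:energy}
\nm{u(t)}_2+\nm{\rho(t)}_\infty\le C.
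\end{equation}
We use the following Gagliardo--Nirenberg inequalities \cite{N59}:
\begin{align}
\nm{\nabla\theta}_2&\lesssim\nm\theta_2^{1-\frac1s}\nm\theta_{H^s}^{\frac1s}\quad(s\ge1),&
\nm{\nabla\theta}_4&\lesssim\nm\theta_2^{\frac18}\nm\theta_{H^2}^{\frac78},\label{eq:GN1}\\
\nm{\nabla\theta}_\infty&\lesssim\nm\theta_2^{1-\frac5{2s}}\nm\theta_{H^s}^{\frac5{2s}}\quad(s\ge3),&
\nm{\nabla^j\theta}_\infty&\lesssim\nm\theta_2^{\frac{6-2j}9}\nm\theta_{C^3}^{\frac{2j+3}9}\quad(1\le j\le3).\label{eq:GN2}
\end{align}

\subsection{Transported quantities}

\begin{lemma}[Ertel]\label{lem:ertel}
If $D_tV=V\cdot\nabla u+S$ and $\theta$ is transported, then $D_t(V\cdot\nabla\theta)=S\cdot\nabla\theta$.
\end{lemma}

\begin{proof}
We have $D_t\partial_i\theta=-\partial_iu_j\,\partial_j\theta$, so the two terms containing $\nabla u$ cancel.
\end{proof}

The curl of the momentum equation in \eqref{eq:B} is
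\begin{equation}\label{eq:vort}
D_t\omega=\omega\cdot\nabla u+e_3\times\nabla\rho.
\end{equation}
Applying Lemma \ref{lem:ertel} first with $\theta=\rho$ and then with $\theta=q$ gives
\begin{equation}\label{eq:DK}
D_tq=0,\qquad D_tK=(e_3\times\nabla\rho)\cdot\nabla q=B_3.
\end{equation}

\begin{lemma}\label{lem:det}
The field $B$ is divergence free. If $\chi$ is transported, then so is $B\cdot\nabla\chi$.
\end{lemma}

\begin{proof}
We have $B=\curl(\rho\nabla q)$. The function $B\cdot\nabla\chi$ is the Jacobian determinant of the map $(\rho,q,\chi)$. Since $(\rho,q,\chi)\circ X_t=(\rho_0,q_0,\chi_0)$ and $\det\nabla X_t=1$, the second claim follows from the chain rule.
\end{proof}

\subsection{Motion of the wall}

For $a\in\Sigma$, let $J(a,t)>0$ be the area Jacobian of $X_t|_\Sigma$, and set
\[
\lambda(a,t):=\frac1{J(a,t)},\qquad \Lambda(a,t):=\int_0^t\lambda(a,\tau)\,d\tau.
\]

\begin{lemma}\label{lem:wall}
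Along the trajectory $X_t(a)$ of a point $a\in\Sigma$,
\[
\omega_3=\lambda\,\omega_{0,3}(a),\qquad B_3=\lambda B_{0,3}(a),\qquad K=K_0(a)+\Lambda B_{0,3}(a).
\]
In particular, $\int_\Sigma|\omega_3|\,dx_h$ is constant in time.
\end{lemma}

\begin{proof}
Since $\partial_tJ=J\,\nabla_h\cdot u_h=-J\,\partial_3u_3$, we have $\partial_t\lambda=\lambda\,\partial_3u_3$. On $\Sigma$ both $u_3$ and $\nabla_hu_3$ vanish. The third component of \eqref{eq:vort} thus reads $D_t\omega_3=\omega_3\partial_3u_3$, which gives the first formula and the last claim. The second formula is the chain rule, because $B_3$ is the Jacobian of $(\rho,q)|_\Sigma$. The third follows from \eqref{eq:DK}.
\end{proof}

The wall has finite area, so it cannot expand near most particles for most of the time.

\begin{lemma}\label{lem:area}
For every nonempty open set $E\subseteq\Sigma$ and every $0<t<T$, there is $a\in E$ with $\Lambda(a,t)\ge t|E|/|\Sigma|$.
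\end{lemma}

\begin{proof}
We have $\int_E\int_0^tJ\,d\tau\,da\le t|\Sigma|$. Hence some $a\in E$ satisfies $\int_0^tJ(a,\tau)\,d\tau\le t|\Sigma|/|E|$. The Cauchy--Schwarz inequality gives $t^2\le\Lambda(a,t)\int_0^tJ(a,\tau)\,d\tau$.
\end{proof}

\subsection{The generic class}

\begin{lemma}\label{lem:generic}
The set $\G$ is open in the $C^2$ topology and dense in the $C^\infty$ topology of $\mathcal X$.
\end{lemma}

\begin{proof}
The value of $\omega_{0,3}B_{0,3}$ at a point is a polynomial in the first and second derivatives of the data at that point. This proves openness.

Next we exhibit an element of $\G$. Let $\eta(x_3)$ be smooth, equal to $1$ near $0$, and equal to $0$ for $x_3\ge\frac12\min H$. Put
\[
v=(\eta(x_3)\cos x_2,0,0),\qquad \sigma=\sin x_1-x_3 .
\]
Then $(v,\sigma)\in\mathcal X$. Near $\Sigma$ this pair has $\omega=(f+\sin x_2)e_3$, $q=-f-\sin x_2$ and $B_3=-\cos x_1\cos x_2$. So $\omega_3B_3\neq0$ at some $a\in\Sigma$.

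Given any $(u_0,\rho_0)\in\mathcal X$, consider the data $(1-\varepsilon)(u_0,\rho_0)+\varepsilon(v,\sigma)$. Their value of $\omega_3B_3$ at $a$ is a polynomial in $\varepsilon$ that does not vanish at $\varepsilon=1$. These data therefore lie in $\G$ for all but finitely many $\varepsilon$.
\end{proof}

\section{Growth in the bulk}\label{sec:bulk}

Lemma \ref{lem:wall} only concerns a set of zero volume. To obtain growth in $L^1(\Omega)$, we average $K$ against a transported weight that is monotone along the field lines of $B$.

\subsection{Proof of Theorem \ref{thm:bulk}}

\begin{proposition}\label{prop:weight}
Suppose that $B_{0,3}(a_*)\neq0$ for some $a_*\in\Sigma$. Then there is $\chi_0\in C^\infty(\overline\Omega)$ with $|\chi_0|\le1$ such that:
\begin{enumerate}
\item[(a)] $\chi_0$ vanishes on $\partial\Omega\setminus\Sigma$, and $\chi_0B_{0,3}\ge0$ on $\Sigma$;
\item[(b)] the function $m_0:=-B_0\cdot\nabla\chi_0$ is nonnegative and not identically zero.
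\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem:bath}
If $m\ge0$ is bounded on $\Omega$ and $\nm m_1>0$, then
\[
\int_\Omega x_3m\,dx\ge\frac{\nm m_1^2}{2|\Sigma|\nm m_\infty}.
\]
\end{lemma}

Both statements are proved in Section \ref{sec:aux}.

\begin{proof}[Proof of Theorem \ref{thm:bulk}]
The first assertion is Lemma \ref{lem:generic}. Let $\chi$ be the transported scalar with initial value $\chi_0$. By Lemma \ref{lem:det}, $m:=-B\cdot\nabla\chi$ is transported too. It is therefore nonnegative, with constant $L^1$ and $L^\infty$ norms. Define
\[
I(t):=\int_\Omega\chi K\,dx.
\]
By \eqref{eq:DK} and $\dv B=0$,
\[
I'(t)=\int_\Omega\chi B\cdot\nabla x_3\,dx=\int_\Omega x_3m\,dx+\int_{\partial\Omega}x_3\chi B\cdot n\,dS.
\]
The boundary integral vanishes, since $x_3=0$ on $\Sigma$ and $\chi=0$ on the rest of $\partial\Omega$. Lemma \ref{lem:bath} now gives
\[
\nm{K(t)}_1\ge I(t)\ge\frac{\nm{m_0}_1^2}{2|\Sigma|\nm{m_0}_\infty}\,t-\nm{K_0}_1,
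\]
which is \eqref{eq:L1}.

For \eqref{eq:Hs}, put $N:=1+\nm u_{H^s}+\nm\rho_{H^s}$. Since $N\ge1$, it suffices to prove
\begin{equation}\label{eq:Kupper}
\nm K_1\lesssim N^{\frac{4s+3}{2s(s-1)}}.
\end{equation}
If $s=2$, then \eqref{eq:energy} and \eqref{eq:GN1} give $\nm\omega_4+\nm{\nabla\rho}_4\lesssim N^{7/8}$. Therefore
\[
\nm K_1\lesssim\nm\omega_4\nm{\nabla\omega}_2\nm{\nabla\rho}_4+\nm\omega_4^2\nm{\nabla^2\rho}_2\lesssim N^{11/4}.
\]
If $s\ge3$, the standard product estimate and \eqref{eq:GN2} give
\[
\nm q_{H^{s-1}}\lesssim\nm\omega_\infty\nm{\nabla\rho}_{H^{s-1}}+\nm{\nabla\rho}_\infty\nm\omega_{H^{s-1}}\lesssim N^{1+\frac5{2s}}.
\]
The norm $\nm q_2$ is conserved, so \eqref{eq:GN1} yields $\nm{\nabla q}_2\lesssim N^{\frac{2s+5}{2s(s-1)}}$. Also $\nm\omega_2\lesssim N^{1/s}$. The product of these two bounds is \eqref{eq:Kupper}.
\end{proof}

\begin{remark}
The proof does not use the condition $\omega_{0,3}(a_*)\neq0$. Thus any global smooth solution that stays bounded in $H^2$ must have $\nabla_h\rho$ and $\nabla_hq$ linearly dependent at every point of $\Sigma$ and every time. This applies, for example, to all smooth time-periodic solutions.
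\end{remark}

\subsection{Proofs of auxiliary results}\label{sec:aux}

\begin{proof}[Proof of Proposition \ref{prop:weight}]
Extend $\rho_0$ and $q_0$ smoothly across $\Sigma$. The map $(\rho_0,q_0,x_3)$ has Jacobian $B_{0,3}$. By the inverse function theorem, it is a diffeomorphism from a small neighborhood $U$ of $a_*$ onto $D\times(-h,h)$, where $D\subseteq\R^2$ is a disk. We may assume that $U$ stays away from the upper boundary and that $B_{0,3}$ has a constant sign $\varsigma\in\{\pm1\}$ in $U$.

Choose a nonzero $\alpha\in C_c^\infty(D)$ with $0\le\alpha\le1$. Choose a smooth nonincreasing $\beta:[0,\infty)\to[0,1]$ with $\beta(0)=1$ and $\beta=0$ on $[h/2,\infty)$. Set
\[
\chi_0:=\varsigma\,\alpha(\rho_0,q_0)\,\beta(x_3)\quad\text{in }U\cap\overline\Omega,
\]
and extend it by zero. The extension is smooth because its support is a compact subset of $U\cap\overline\Omega$. Property (a) is immediate. Since $B_0\cdot\nabla\rho_0=B_0\cdot\nabla q_0=0$, we have
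\[
m_0=|B_{0,3}|\,\alpha(\rho_0,q_0)\,|\beta'(x_3)|\quad\text{in }U\cap\overline\Omega,
\]
which gives (b).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:bath}]
The set $\Omega\cap\{x_3\le h\}$ has volume at most $|\Sigma|h$. Hence
\[
\int_\Omega x_3m\,dx=\int_0^\infty\int_{\Omega\cap\{x_3>h\}}m\,dx\,dh
\ge\int_0^\infty\big(\nm m_1-|\Sigma|\nm m_\infty h\big)_+\,dh
=\frac{\nm m_1^2}{2|\Sigma|\nm m_\infty}.\qedhere
\]
\end{proof}

\subsection{The variable-density Euler equations}\label{sec:IE}

For \eqref{eq:IE}, the height $x_3$ is replaced by $\Psi:=gx_3-\frac12|u|^2$. This function does not vanish on the wall, but it has a favorable sign there.

\begin{proof}[Proof of Theorem \ref{thm:IE}]
Take $\varepsilon_*$ small enough that $\frac12\le\rho\le2$, and put $\zeta:=\curl(\rho u)$. The momentum equation can be written as
\[
\partial_t(\rho u)-u\times\zeta=-\nabla(p+\rho|u|^2)-\rho\nabla\Psi.
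\]
Its curl is $D_t\zeta=\zeta\cdot\nabla u+\nabla\Psi\times\nabla\rho$. Let $q:=\curl u\cdot\nabla\rho$ and $B:=\nabla\rho\times\nabla q$. By Lemma \ref{lem:ertel}, the scalar $\rho q=\zeta\cdot\nabla\rho$ is transported, and hence so is $q$. A second application of that lemma gives
\[
D_t(\zeta\cdot\nabla q)=B\cdot\nabla\Psi.
\]
Lemma \ref{lem:det} and the formula $B_3=\lambda B_{0,3}$ on $\Sigma$ remain valid, since they use only the transport of $\rho$ and $q$.

Let $B^*$ be the field \eqref{eq:KB} of the pair $(v,\sigma)$. Let $\chi_0$ and $m^*=-B^*\cdot\nabla\chi_0$ be given by Proposition \ref{prop:weight} for that pair. We have $B_0=\varepsilon^2\varepsilon'B^*$. If $\chi$ is the transported scalar with initial value $\chi_0$, then $m:=-B\cdot\nabla\chi$ is transported with initial value $\varepsilon^2\varepsilon'm^*$. The ratio $V:=\nm m_1/\nm m_\infty$ is thus independent of $t$, $\varepsilon$ and $\varepsilon'$. Moreover, $\chi B_3\ge0$ on $\Sigma$ at all times.

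On $\Sigma$ we have $n=-e_3$ and $\Psi=-\frac12|u|^2$. Integration by parts and Lemma \ref{lem:bath} give
\[
\frac d{dt}\int_\Omega\chi\,\zeta\cdot\nabla q\,dx
=\int_\Omega\Psi m\,dx+\frac12\int_\Sigma|u|^2\chi B_3\,dx_h
\ge\frac{\nm m_\infty}2\left(\frac{gV^2}{|\Sigma|}-\nm u_2^2\right).
\]
The energy $\frac12\int\rho|u|^2+g\int(\rho-1)x_3$ is conserved, and $\nm{\rho-1}_\infty=\varepsilon\nm\sigma_\infty$. Hence $\nm u_2^2\le C_*(\varepsilon'^2+\varepsilon)$, with $C_*$ independent of $t$, $\varepsilon$ and $\varepsilon'$. For small $\varepsilon_*$, the derivative above is bounded below by a positive constant. This proves the first estimate.

For the second, let $N:=1+\nm u_{H^2}+\nm\rho_{H^2}$. The embeddings $H^2\subseteq L^\infty\cap W^{1,4}$ give $\nm\zeta_4\lesssim N^2$ and $\nm{\nabla q}_{4/3}\lesssim N^2$. Thus $\nm{\zeta\cdot\nabla q}_1\lesssim N^4$.
\end{proof}

\section{Growth of the scalars and of the velocity}\label{sec:wall}

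We return to Hypotheses \ref{hyp} and prove Theorem \ref{thm:wall}. Its two estimates require different arguments.

\subsection{The transported scalars}

If $\nabla_h\rho$ and $\nabla q$ stay small, the growth of $K$ must come from the horizontal vorticity. We show that this vector would then rotate relative to the scalar gradients, which is incompatible with $K$ keeping its sign. On $\Sigma$, define
\[
P:=\omega_h\cdot\nabla_h\rho=q-\omega_3\partial_3\rho,\qquad
Q:=\omega_h\cdot\nabla_hq=K-\omega_3\partial_3q.
\]

\begin{lemma}\label{lem:rotation}
On $\Sigma$, we have $Q\,D_tP-P\,D_tQ=B_3\big(\omega_3|\omega_h|^2-P\big)$.
\end{lemma}

\begin{proof}
Since $\nabla_hu_3=0$ on $\Sigma$, the vector $b:=\partial_3u_h$ equals $(\omega_2,-\omega_1)$ there. For a transported scalar $\theta$ we have $D_t\partial_3\theta=-b\cdot\nabla_h\theta-\partial_3u_3\,\partial_3\theta$. Together with $D_t\omega_3=\omega_3\partial_3u_3$, this gives
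\[
D_t(\omega_3\partial_3\theta)=-\omega_3\,b\cdot\nabla_h\theta.
\]
By \eqref{eq:DK}, it follows that $D_tP=\omega_3\,b\cdot\nabla_h\rho$ and $D_tQ=B_3+\omega_3\,b\cdot\nabla_hq$. It remains to note that
\[
(\omega_h\cdot\nabla_hq)(b\cdot\nabla_h\rho)-(\omega_h\cdot\nabla_h\rho)(b\cdot\nabla_hq)
=B_3\,(b_1\omega_2-b_2\omega_1)=B_3|\omega_h|^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{eq:scalars}]
Fix $t$, and let $N\ge1$ be the left-hand side of \eqref{eq:scalars}. Choose a disk $E\subseteq\Sigma$ around $a_*$ on which $|\omega_{0,3}|\ge c_0$ and $|B_{0,3}|\ge c_0$, where $c_0>0$. By Lemma \ref{lem:area}, there is $a\in E$ with $L:=\Lambda(a,t)\ge ct$. All quantities below are evaluated on the trajectory of $a$. Let $t_1<t$ be the time at which $\Lambda=L/2$.

By Lemma \ref{lem:wall}, we have $c_0\lambda\le|B_3|\le N^2$ on $[0,t]$. Hence $|\omega_3\partial_3q|\le CN^3$. The formula for $K$ in the same lemma gives
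\[
|Q|\ge\tfrac12c_0L-C_1N^3\qquad\text{on }[t_1,t].
\]
If $C_1N^3\ge c_0L/4$, then $N\gtrsim t^{1/3}$ and we are done.

Otherwise $|Q|\ge c_0L/4$ on $[t_1,t]$. The angle $\vartheta:=\arctan(P/Q)$ is then smooth on this interval, and Lemmas \ref{lem:wall} and \ref{lem:rotation} give
\begin{equation}\label{eq:angle}
\vartheta'=\omega_{0,3}(a)B_{0,3}(a)\,\frac{\lambda^2|\omega_h|^2}{P^2+Q^2}-B_{0,3}(a)\,\frac{\lambda P}{P^2+Q^2}.
\end{equation}
The first term has a fixed sign. Since $P^2+Q^2\le N^2|\omega_h|^2$, its modulus is at least $c_0^2\lambda^2/N^2$. The modulus of the second term is at most $C\lambda/|Q|\le C\lambda/L$, so its integral over $[t_1,t]$ is bounded by $C$. As $|\vartheta|<\pi/2$, integrating \eqref{eq:angle} gives
\[
\int_{t_1}^t\lambda^2\,d\tau\le CN^2.
\]
By the Cauchy--Schwarz inequality, the left-hand side is at least $L^2/(4t)\gtrsim t$. Thus $N\gtrsim t^{1/2}\ge t^{1/3}$.
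\end{proof}

\subsection{The velocity}

A stratified density exerts no torque, so the velocity cannot control all derivatives of $\rho$. It does control the derivatives of $\rho$ along a suitable family of nearly horizontal surfaces. The remaining, stratified part contributes to $K$ a single term of fixed sign, up to a controlled error. A splitting into stratified and unstratified parts, with respect to fixed horizontal lines, is used in \cite{HKY25,KS26}. Here the surfaces are the level sets of the time-averaged height of fluid particles.

\subsubsection{Proof of the velocity estimate}

\begin{proposition}\label{prop:onesided}
Under Hypotheses \ref{hyp}, fix $1\le t<T$ and let $M$ be the left-hand side of \eqref{eq:velocity}. Then there are a number $\kappa\in\R$ and a real function $\nu$ on $\Sigma$ such that
\[
|K(\cdot,t)-\kappa\nu^2|\le CM^3\qquad\text{on }\Sigma.
\]
\end{proposition}

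\begin{proof}[Proof of \eqref{eq:velocity}]
The function $B_{0,3}=\partial_1(\rho_0\partial_2q_0)-\partial_2(\rho_0\partial_1q_0)$ has zero integral over $\Sigma$ and does not vanish identically. So there are $c_1>0$ and nonempty open sets $E_\pm\subseteq\Sigma$ on which $\pm B_{0,3}\ge c_1$. Applying Lemmas \ref{lem:wall} and \ref{lem:area} to both sets, we obtain
\[
\max_\Sigma K(\cdot,t)\ge ct-C,\qquad \min_\Sigma K(\cdot,t)\le-ct+C.
\]
By Proposition \ref{prop:onesided}, we have $K(\cdot,t)\ge-CM^3$ on $\Sigma$ if $\kappa\ge0$, and $K(\cdot,t)\le CM^3$ on $\Sigma$ if $\kappa\le0$. In either case $M^3\gtrsim t$.
\end{proof}

\subsubsection{Proof of the auxiliary proposition}

\begin{proof}[Proof of Proposition \ref{prop:onesided}]
Set $A:=M^{5/9}\ge1$ and $\ell:=M^{-2/9}\le1$. Note that $\ell^{-1}\le A$ and $A^5\ell^{-1}=M^3$. We use the rescaled norms
\[
[\theta]_k:=\sum_{j=0}^k\ell^j\nm{\nabla^j\theta}_\infty,\qquad k\le2,
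\]
which satisfy $[\theta_1\theta_2]_k\lesssim[\theta_1]_k[\theta_2]_k$. By \eqref{eq:energy} and \eqref{eq:GN2},
\begin{equation}\label{eq:scaled}
[\nabla u(\tau)]_2+[\omega(\tau)]_2\lesssim A\qquad\text{for }t-1\le\tau\le t.
\end{equation}

\emph{Step 1: the averaged height.} Let $Y_s(x)$ be the position at time $t-s$ of the particle that is at $x$ at time $t$. Thus $\partial_sY_s=-u(Y_s,t-s)$. Put $F_s:=\nabla Y_s$, with entries $\partial_j(Y_s)_i$. Let $\delta:=c_2/A$, where $0<c_2\le1$ is a small constant. By \eqref{eq:scaled} and Gr\"onwall's inequality, we can choose $c_2$ so that $|F_s-\mathrm{Id}|\le\frac12$ for $0\le s\le\delta$.

Differentiating the flow equation two and three times gives
\[
|\partial_s\nabla^2Y_s|\lesssim A|\nabla^2Y_s|+A\ell^{-1},\qquad
|\partial_s\nabla^3Y_s|\lesssim A|\nabla^3Y_s|+A\ell^{-1}|\nabla^2Y_s|+A\ell^{-2}.
\]
Hence $[F_s]_2\lesssim1$ for $0\le s\le\delta$. Since $\det F_s=1$, also $[F_s^{-1}]_2\lesssim1$. Define
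\[
\varphi(x):=\frac1\delta\int_0^\delta(Y_s(x))_3\,ds.
\]
Then
\begin{equation}\label{eq:phi}
\varphi|_\Sigma=0,\qquad \tfrac12\le\partial_3\varphi\le\tfrac32,\qquad [\nabla\varphi]_2+[1/\partial_3\varphi]_2\lesssim1.
\end{equation}

\emph{Step 2: Cauchy's formula.} Let $W_s:=F_s^{-1}\omega(Y_s,t-s)$. By \eqref{eq:vort},
\[
\partial_sW_s=-F_s^{-1}\big(e_3\times(\nabla\rho)(Y_s,t-s)\big)=-\nabla(Y_s)_3\times\nabla\rho(\cdot,t).
\]
The second equality uses $\rho(Y_s(x),t-s)=\rho(x,t)$ and the identity $F^{-1}(y\times y')=F^Ty\times F^Ty'$, valid when $\det F=1$. From now on all fields are taken at time $t$. Integrating in $s$, we find
\[
\delta\,\nabla\varphi\times\nabla\rho=\omega-W_\delta.
\]
By Step 1 and \eqref{eq:scaled}, we have $[\omega-W_\delta]_2\lesssim A$. Therefore
\begin{equation}\label{eq:cross}
[\nabla\varphi\times\nabla\rho]_2\lesssim A^2.
\end{equation}

\emph{Step 3: derivatives along the level surfaces.} The coordinate vector fields of the coordinates $(x_1,x_2,\varphi)$ are
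\[
T_i:=\partial_i-(\partial_i\varphi)Z\quad(i=1,2),\qquad Z:=(\partial_3\varphi)^{-1}\partial_3.
\]
They commute, and $T_i=\partial_i$ on $\Sigma$. A direct computation gives
\[
T_1\rho=\frac{(\nabla\varphi\times\nabla\rho)_2}{\partial_3\varphi},\qquad
T_2\rho=-\frac{(\nabla\varphi\times\nabla\rho)_1}{\partial_3\varphi}.
\]
So $[T_i\rho]_2\lesssim A^2$ by \eqref{eq:phi} and \eqref{eq:cross}. Commuting $T_i$ with $Z$, we obtain on $\Sigma$
\begin{equation}\label{eq:tangential}
|\partial_iZ\rho|=|ZT_i\rho|\lesssim A^2\ell^{-1},\qquad
|\partial_iZ^2\rho|=|Z^2T_i\rho|\lesssim A^2\ell^{-2}.
\end{equation}
Let $\kappa$ be the mean of $Z^2\rho$ over $\Sigma$. Since $\Sigma$ is connected, it follows that
\begin{equation}\label{eq:kappa}
|Z^2\rho-\kappa|\lesssim A^2\ell^{-2}\qquad\text{on }\Sigma.
\end{equation}

\emph{Step 4: the first normal derivative.} Put $\nu:=\omega\cdot\nabla\varphi$, so that $\omega\cdot\nabla=\omega_1T_1+\omega_2T_2+\nu Z$. Then
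\begin{equation}\label{eq:qsplit}
q=r+\nu Z\rho,\qquad r:=\omega_1T_1\rho+\omega_2T_2\rho,\qquad [r]_1\lesssim A^3,\qquad [\nu]_1\lesssim A.
\end{equation}
By Lemma \ref{lem:wall} and Hypotheses \ref{hyp}, $\int_\Sigma|\omega_3|\,dx_h$ is a positive constant. Hence $|\nu|=|\omega_3|\,\partial_3\varphi\ge c$ at some point of $\Sigma$. Since $\nm q_\infty$ is conserved, \eqref{eq:qsplit} gives $|Z\rho|\lesssim A^3$ at that point. By \eqref{eq:tangential} and $\ell^{-1}\le A$,
\begin{equation}\label{eq:Zrho}
|Z\rho|\lesssim A^3\qquad\text{on all of }\Sigma.
\end{equation}

\emph{Step 5: conclusion.} Applying $\omega\cdot\nabla$ to \eqref{eq:qsplit} gives, on $\Sigma$,
\[
K-\kappa\nu^2=\omega\cdot\nabla r+(\omega\cdot\nabla\nu)Z\rho+\nu\,\omega_h\cdot\nabla_hZ\rho+\nu^2(Z^2\rho-\kappa).
\]
By \eqref{eq:tangential}--\eqref{eq:Zrho}, the four terms are bounded by constant multiples of $A^4\ell^{-1}$, $A^5\ell^{-1}$, $A^4\ell^{-1}$ and $A^4\ell^{-2}$, respectively. Each of these is at most $A^5\ell^{-1}=M^3$.
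\end{proof}

\subsection{Discussion of assumptions and sharpness}\label{sec:discussion}

Some nondegeneracy of the data is necessary. The steady states \eqref{eq:wind} show that a nonconstant density on the wall is not sufficient, even together with nonzero normal vorticity.

The flat wall is essential to the method. It makes the boundary term vanish in the proof of Theorem \ref{thm:bulk}, and it gives $B_3$ a fixed sign along wall trajectories. We have no result for a container without a horizontal boundary component, or for a domain without boundary.

We do not claim that the exponents are optimal. Finally, Yudovich's conjecture for homogeneous fluids concerns one derivative of the vorticity. Estimate \eqref{eq:scalars} is its counterpart for the transported scalars of \eqref{eq:B}, while \eqref{eq:velocity} involves two derivatives of the vorticity. Whether $\nabla\omega$ alone is unbounded for generic solutions of \eqref{eq:B} remains open.

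\begin{thebibliography}{99}\small
\bibitem{AS26} T. Alazard and A. R. Said, \emph{Generic small-scale creation in the two-dimensional Euler equation}, arXiv:2603.13079.
\bibitem{ABC26} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu, \emph{Finite-time singularity formation for the three-dimensional Euler equations}, arXiv:2611.26772.
\bibitem{BV80} H. Beir\~ao da Veiga and A. Valli, \emph{Existence of $C^\infty$ solutions of the Euler equations for nonhomogeneous fluids}, Comm. Partial Differential Equations 5 (1980).
\bibitem{CH22} J. Chen and T. Y. Hou, \emph{Stable nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data I: Analysis}, arXiv:2210.07191.
\bibitem{DE23} T. D. Drivas and T. M. Elgindi, \emph{Singularity formation in the incompressible Euler equation in finite and infinite time}, EMS Surv. Math. Sci. 10 (2023).
\bibitem{DEJ24} T. D. Drivas, T. M. Elgindi and I.-J. Jeong, \emph{Twisting in Hamiltonian flows and perfect fluids}, Invent. Math. 238 (2024).
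\bibitem{E42} H. Ertel, \emph{Ein neuer hydrodynamischer Wirbelsatz}, Meteorol. Z. 59 (1942).
\bibitem{GH10} J. D. Gibbon and D. D. Holm, \emph{The dynamics of the gradient of potential vorticity}, J. Phys. A 43 (2010).
\bibitem{HKY25} Z. Hu, A. Kiselev and Y. Yao, \emph{Suppression of chemotactic singularity by buoyancy}, Geom. Funct. Anal. 35 (2025).
\bibitem{KPY25} A. Kiselev, J. Park and Y. Yao, \emph{Small scale formation for the 2D Boussinesq equation}, arXiv:2211.05070.
\bibitem{KS26} A. Kiselev and N. A. Sarsam, \emph{A Nash stratification inequality and global regularity for a chemotaxis-fluid system on general 2D domains}, arXiv preprint, March 2026.
\bibitem{KS14} A. Kiselev and V. \v{S}ver\'ak, \emph{Small scale creation for solutions of the incompressible two-dimensional Euler equation}, Ann. of Math. 180 (2014).
\bibitem{KT87} M. V. Kurgansky and M. S. Tatarskaya, \emph{The potential vorticity concept in meteorology: a review}, Izv. Atmos. Ocean. Phys. 23 (1987).
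\bibitem{MSY08} A. Morgulis, A. Shnirelman and V. Yudovich, \emph{Loss of smoothness and inherent instability of 2D inviscid fluid flows}, Comm. Partial Differential Equations 33 (2008).
\bibitem{N91} N. S. Nadirashvili, \emph{Wandering solutions of the two-dimensional Euler equation}, Funct. Anal. Appl. 25 (1991).
\bibitem{N59} L. Nirenberg, \emph{On elliptic partial differential equations}, Ann. Scuola Norm. Sup. Pisa 13 (1959).
\bibitem{T75} R. Temam, \emph{On the Euler equations of incompressible perfect fluids}, J. Funct. Anal. 20 (1975).
\bibitem{Y74} V. I. Yudovich, \emph{The loss of smoothness of the solutions of Euler equations with time}, Dinamika Sploshn. Sredy 16 (1974).
\bibitem{Y00} V. I. Yudovich, \emph{On the unbounded increase in vorticity and velocity circulation in stratified and homogeneous fluid flows}, Math. Notes 68 (2000), 533--540.
\bibitem{Z26} F. Zheng, \emph{Finite-time blowup of the Euler equation without forcing}, arXiv:2610.02509 (an exposition of a construction by OpenAI).
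\end{thebibliography}
\end{document}
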